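\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\tp}{^{\top}}
\newcommand{\dg}{^{\dagger}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\Ot}{\tilde O}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\nm}[1]{\|#1\|}
\newcommand{\arc}[1]{\langle #1\rangle}

\title{Directed Laplacian Solvers with Polyloglog Overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that linear systems in directed Eulerian Laplacians can be solved within the best time bound known for undirected Laplacians, up to the exponent of $\log\log n$. On a graph with $n$ vertices, $m$ arcs and polynomially bounded weights, our algorithm reaches relative error $\eps$ with constant probability in expected time
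\[
O\big(m(\log\log n)^{O(1)}\log(1/\eps)\big),
\]
preprocessing included. If $m\ge n\log^C n$ for a suitable constant $C$, the time is $O(m\log(1/\eps))$. The best previous bound, which combines the block elimination of Peng and Song with later Eulerian sparsifiers, was $m\log^3 n+n\log^6 n$ up to $\log\log n$ factors. Our main tool is a random shortcutting procedure that thins a flow by a factor $2^h$. Its error is bounded by a random Laplacian whose expectation is only $O(h^2)$ times that of the original graph.
\end{abstract}

\section{Introduction}

Stationary distributions, hitting times and PageRank vectors of directed graphs can all be computed by solving linear systems in directed Laplacians. These systems reduce to the Eulerian case, in which the weighted in-degree of each vertex equals its out-degree~\cite{CKPPSV16,AJSS19}. Eulerian systems were first solved in almost-linear time in~\cite{CKPPRSV17}, and in nearly-linear time in~\cite{CKKPPRS18}.

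Peng and Song~\cite{PS22} gave a solver that uses Eulerian sparsification as a black box. If the sparsifiers have $\mathcal N_{\rm S}(n)$ edges, their solve phase takes time $O(\mathcal N_{\rm S}(n)\log n\log(n/\eps))$, after a preprocessing phase dominated by calls to the sparsifier. Later speedups came from better sparsifiers. The best total time we know of is $\Ot(m\log^3n+n\log^6n)$~\cite{JSSTZ25}, where $\Ot(\cdot)$ hides powers of $\log\log n$. Eulerian sparsifiers of linear size are now known to exist~\cite{PSZZ26}, but even if they came for free, the term $n\log n\log(n/\eps)$ would remain in this approach.

Undirected systems, in contrast, can be solved in expected time $\Ot(m\log(1/\eps))$ by the algorithm of Jambulapati and Sidford~\cite{JS21}. We obtain the same bound for Eulerian graphs.

\begin{theorem}\label{thm:main}
Let $L$ be the Laplacian of a strongly connected Eulerian graph with $n$ vertices, $m$ arcs and weights in $[1,n^{O(1)}]$, and let $U=(L+L\tp)/2$. Given $b\perp\one$, $\eps\in(0,1/2]$ and $p\in[n^{-O(1)},1/2]$, we can compute a vector $x$ that satisfies
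\[
\nm{x-L\dg b}_U\le\eps\,\nm{L\dg b}_U
\]
with probability at least $1-p$, in expected time
\[
O\Big(\min\big\{m(\log\log n)^{O(1)},\ m+n\log^{O(1)}n\big\}\cdot\log\frac1{\eps p}\Big).
\]
\end{theorem}

For success with high probability, the total time is $\Ot(m\log(n/\eps))$. On sparse graphs this is less than the solve phase of~\cite{PS22} alone, whatever sparsifier is used there. For constant $p$ and $m\ge n\log^Cn$, the time is that of $O(\log(1/\eps))$ multiplications by $L$. The reductions of~\cite{CKPPSV16,CKPPRSV17,AJSS19} call an Eulerian solver as a black box, so Theorem~\ref{thm:main} can be substituted for each of their calls that has polynomially bounded weights.

We do not obtain $O(m\log(1/\eps))$ on sparse graphs. To our knowledge, that bound is open even in the undirected case. Our exponent of $\log\log n$ is large, and the recursion gains only for extremely large $n$, so the result is an asymptotic one. We count exact arithmetic operations, including $\lfloor\cdot\rfloor$ and $\lfloor\log_2(\cdot)\rfloor$, at unit cost.

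\subsection{Related Works}

The closest algorithm in outline is the deterministic $m^{1+o(1)}$ time solver of Kyng, Meierhans and Probst Gutenberg~\cite{KMP22}. They introduced \emph{partial symmetrization}, which adds a multiple of $U$ to $L$ so that large errors in the directed part can be tolerated. They sparsify the directed and undirected parts separately, let the density build up over several elimination rounds, and branch the recursion at each sparsification. We follow this outline. Their sparsification loses a factor $n^{o(1)}$. Ours loses a factor that is polylogarithmic in the ratio by which the number of edges drops.

Our elimination step is the partial block elimination of~\cite{KLPSS16,PS22}, expressed through the first of the augmented matrices of~\cite{PS22}. Replacing product graphs by expanders goes back to~\cite{RV05,KLPSS16}, and a degree-preserving version appears in~\cite{KMP22}.

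The sparsification step draws on several earlier ideas. Splitting weights into binary digits, moving small digits onto a spanning tree, and doubling some edges of a cycle while deleting the others all appear in~\cite{CGPSSW18}. Joining pairs of edges into virtual edges and then orienting them is a technique from distributed degree splitting~\cite{GHKMSU17}. What we add is a random choice of the pairs, and a bound on the expected energy of the virtual edges. Repairing degrees inside expanders is from~\cite{CKPPRSV17,KMP22}, and decomposing only a sample of the graph is used in~\cite{JS21}. Preconditioning in expectation is due to~\cite{CKPPR14}, and peeling off many subgraphs to certify small resistances is due to~\cite{KX16}. The undirected analog of the bound $m+n\log^{O(1)}n$ is in~\cite{KLP12}.

\section{Preliminary}

\subsection{Notations}

Throughout, $n$ is the number of vertices of the input, and we assume it exceeds a large constant. Logarithms are to base $2$, and
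\[
\la=\log\log n .
\]
Inside a lemma, $\nu$ and $m$ denote the numbers of vertices and edges of the graph at hand. For a positive semidefinite $N$ we write $\nm x_N=\sqrt{x\tp Nx}$. With $e_u$ the standard basis vectors, put
\[
[u,v]=(e_u-e_v)(e_u-e_v)\tp,\qquad p\wedge q=pq\tp-qp\tp,\qquad \arc{u,v}=e_u\wedge e_v .
\]
For an edge $e=\{u,v\}$ we also write $[e]=[u,v]$. We write $E\lhd N$ if $|y\tp Ex|\le\nm y_N\nm x_N$ for all $x,y$. This is the asymmetric bound of~\cite{CKPPRSV17,PS22}. Its elementary properties are collected in Appendix~\ref{app:facts}.

\subsection{Laplacians and Flows}

A \emph{Laplacian} is a nonnegative combination of matrices $[u,v]$, and we identify an undirected graph with its Laplacian. A directed graph, possibly with loops and parallel arcs, has directed Laplacian $L=\sum_{u\to v}w_{uv}(e_u-e_v)e_u\tp$. It is \emph{Eulerian} if $L\one=0$, and then
\[
U_L:=\tfrac12(L+L\tp)=\tfrac12\sum_{u\to v}w_{uv}[u,v].
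\]
We write $U$ for $U_L$. The \emph{edges} of $L$ are those of $U$. Moving weight $w$ from an arc $u\to v$ to the path $u\to c\to v$ changes $L$ by
\begin{equation}\label{eq:detour}
w\,(e_c-e_v)(e_c-e_u)\tp .
\end{equation}

A \emph{flow} $f$ is a list of arcs $a=(u_a,v_a)$ with real values $f_a$. It defines the matrices
\[
S_f=\sum_af_a\arc{u_a,v_a},\qquad A_f=\sum_a|f_a|\,[u_a,v_a],
\]
and it is a \emph{circulation} if $S_f\one=0$. Every Eulerian Laplacian has the form $U+S_f$, where $f$ has one arc for each edge $e$ of $U$ and $0\le f_e\le w_e$. Conversely, if $f$ is a circulation and $U-A_f$ is a Laplacian, then $U+S_f$ is an Eulerian Laplacian.

\subsection{Solvers with Constant Expected Error}

\begin{definition}
Let $L$ be a strongly connected Eulerian Laplacian. An \emph{$\eps$-solver} for $L$ is a randomized procedure that, for each $b\perp\one$, returns $x$ with
\[
\E\nm{x-L\dg b}_U^2\le\eps^2\nm{L\dg b}_U^2 .
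\]
Each call uses fresh randomness. A \emph{solver} is a $\frac12$-solver.
\end{definition}

Solution vectors matter only up to multiples of $\one$. We add errors using the triangle inequality for the root mean square. The following standard lemma is proved in Appendix~\ref{app:facts}.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(i)]
\item With $k$ calls to an $\eps$-solver and $O(km)$ further time, we get an $\eps^k$-solver.
\item If $L'$ is Eulerian and $L'-L\lhd\delta U$ with $\delta\le\frac14$, then an $\eps$-solver for $L'$ is a $2(\eps+\delta)$-solver for $L$.
\end{enumerate}
\end{lemma}

By (i), any constant accuracy costs $O(1)$ calls to a solver. We use this without further comment.

To keep the weights polynomially bounded, fix a vertex $v_0$, which will never be eliminated, and let $\St=\sum_u[u,v_0]$. An \emph{instance} is a strongly connected Eulerian Laplacian together with a number $\mu>0$ such that $U\succeq\mu\,\St$. Equivalently, $\nm z_U^2\ge\mu\nm z_2^2$ whenever $z_{v_0}=0$. Its \emph{spread} is $\tr(U)/\mu$. It is \emph{admissible} if $\sqrt n\le\nu\le n$ and the spread is $n^{O(1)}$. The input is admissible with $\mu=1/(2n^2)$.

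To \emph{pad} an instance, add to it the Laplacian $\frac{\mu}{200}\big(\St+\frac1{2m}\sum_e[e]\big)$, where $e$ ranges over its edges. Since $[e]\preceq2\,\St$, the added term is at most $U/100$. By Lemma~\ref{lem:basic}, a solver for the padded instance therefore gives one for the original. After padding an admissible instance, every edge of $\St$ has weight at least $\mu/200$, and the ratio between any two weights is $n^{O(1)}$.

\subsection{Black Boxes}

We write $\mathrm R_H(e)$ for the effective resistance in $H$ between the endpoints of $e$.

\begin{theorem}[{\cite[Theorems 1.5 and 1.6]{JS21}}]\label{thm:js}
Let $U$ be a connected undirected graph with $\nu$ vertices, $m$ edges and polynomially bounded weights.
\begin{enumerate}[(i)]
\item There is a solver for $U$ with expected running time $m(\log\log\nu)^{O(1)}$.
\item For any constant $c\ge1$, in expected time $O(m)$ one can compute with high probability a subgraph $H$ with $\nu+O(m/(\log\log\nu)^c)$ edges, and numbers $\tau_e\ge w_e\mathrm R_H(e)$ with $\sum_e\tau_e=O\big(m(\log\log\nu)^{\sqrt{8c}+1+o(1)}\big)$.
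\end{enumerate}
\end{theorem}

The weights in~\cite{JS21} are integers. Real weights of polynomial ratio can be scaled and rounded with relative error $1/\nu$, which affects only the constants.

\begin{theorem}[{\cite[Theorem 1.2]{SW19}} and Cheeger's inequality]\label{thm:sw}
Let $G$ be an unweighted multigraph with $s=n^{\Theta(1)}$ edges. In time $s\log^{O(1)}n$ one can compute with high probability a partition of its vertices that cuts at most $s/8$ edges and has the following property. For each part $X$ and each vector $x$,
\[
\min_{\bar x\in\mathbb R}\sum_{u\in X}\deg_{G[X]}(u)(x_u-\bar x)^2\le\kappa\,\nm x_{G[X]}^2,\qquad\text{where }\kappa=\log^{O(1)}n .
\]
\end{theorem}

\begin{theorem}[{\cite{CKKPPRS18}; \cite[Theorem 1.1 and Appendix C]{PS22}}]\label{thm:base}
Given a padded admissible instance with $m$ edges and $b\perp\one$, in time $m\log^{O(1)}n$ one can compute with high probability an $x$ with $\nm{x-L\dg b}_U\le\frac12\nm{L\dg b}_U$.
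\end{theorem}

We also use powers of the expanders of Margulis and Gabber--Galil~\cite{GG81}. For every perfect square $k$ and every $\delta\in(0,\frac12)$, they give a doubly stochastic $k\times k$ matrix $X$ with $\nm{X-\one\one\tp/k}_2\le\delta$. It has $k\delta^{-O(1)}$ nonzero entries and can be built in that time.

Here ``high probability'' means $1-n^{-C}$ for a constant $C$ of our choice. We analyze an idealized algorithm, in which a call that fails is replaced by one that succeeds. Section~\ref{sec:solver} accounts for the difference.

\section{Overview}

The solver is recursive. Each level first reduces the number of vertices, and then the number of edges.

\subsection{Letting the Density Grow}

In~\cite{PS22} the whole graph is sparsified after every elimination step. Known fast sparsifiers lose logarithmic factors, so we instead run $t$ rounds of elimination and sparsify only the product graphs created at single vertices. The number of vertices drops by a factor $(16/15)^t$, while the number of arcs grows by at most $2^{t^4}$ (Section~\ref{sec:elim}).

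The extra edges must now be removed using fewer than $(16/15)^t$ recursive calls. It is enough to reduce the number of edges by a factor $R$ at a price of $\log^{O(1)}R$ calls. We do this with $R=\la^{O(1)}$, and take $t\approx(\log\la)^{1/4}$.

\subsection{Thinning a Flow by Random Shortcuts}

Write $L=U+S_f$, and suppose that all arcs of $f$ have value $1$. Join the arcs into walks, ignoring their directions, and push one unit of flow along each walk in a random direction. Half of the arcs vanish on average, and the others double. One new arc between the two ends of each walk restores flow conservation. Long walks need few new arcs.

The new arcs need symmetric weight to keep the matrix a directed Laplacian. This could be costly, because replacing a path of length $\ell$ by one edge can multiply the energy $\nm x_U^2$ by $\ell$. We therefore build the walks by pairing edges \emph{at random}, doubling their length at each step. The cross terms then cancel as they do for a random walk, and the expected energy grows only by a constant factor.

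Weights cause two further difficulties. Only arcs of equal value can be paired, so we first move light arcs along a spanning tree until many of them share endpoints. Also, we can afford only $O(\la)$ binary digits of each value. The remainders are so small that a method with polylogarithmic loss is enough for them. Section~\ref{sec:skew} gives the details.

\subsection{Errors Bounded in Expectation}

The thinned flow is not a spectral approximation of $f$. We know only that its error satisfies $E\lhd N$ for a random Laplacian $N$ of small \emph{expectation}. However, $N$ is explicit, so we can add it to the preconditioner, and a bound on $\E N$ then suffices (Lemma~\ref{lem:dom}). This leaves a symmetric part with many edges, which we sample. The sample may be too weak in a few directions, and one undirected solve removes the effect of those directions (Lemma~\ref{lem:sym}).

\section{Block Elimination without Global Sparsification}\label{sec:elim}

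\begin{theorem}\label{thm:elim}
Let $t$ exceed a large constant, and let $L$ be an instance with $\nu\ge4^t$ vertices and $m$ arcs. In expected time $O(2^{t^4}m)$ we can compute an instance $L'$ such that:
\begin{enumerate}[(i)]
\item $L'$ has between $2^{-t}\nu$ and $(15/16)^t\nu$ vertices, and at most $2^{t^4}m$ arcs;
\item the spread of $L'$ is at most $2^{t^4}$ times that of $L$;
\item one call to a $2^{-t^2}$-solver for $L'$, with $O(2^{t^4}m)$ further time, gives a solver for $L$.
\end{enumerate}
\end{theorem}

Throughout this section $0<\delta\le\frac14$.

\subsection{Eliminating an Independent Set}

\begin{lemma}\label{lem:coupling}
Let $a,b$ be probability vectors, each with at most $d$ nonzero entries. In time $d\delta^{-O(1)}$ we can compute a coupling $\pi$ of $a$ and $b$, with $d\delta^{-O(1)}$ nonzero entries, such that for all $x,y$,
\[
\big|\E_{(i,j)\sim\pi}\,x_iy_j-\E_ax\,\E_by\big|\le\delta\sqrt{\Var_ax\,\Var_by}.
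\]
\end{lemma}

\begin{proof}
Choose a perfect square $k$ between $100d/\delta^2$ and $400d/\delta^2$, and let $\gamma=d/(k+d)\le\delta^2/100$. Since $\sum_i\lfloor(k+d)a_i\rfloor\ge k$, we can write $a=(1-\gamma)a^1+\gamma a^0$, where $a^0,a^1$ are probability vectors and $ka^1$ is integral. Decompose $b$ in the same way.

Take a $k\times k$ expander matrix $X$ with error $\delta/4$. Label $ka^1_i$ of its rows by $i$, and $kb^1_j$ of its columns by $j$. Then $X/k$ gives a coupling $\pi^{11}$ of $a^1$ and $b^1$. Let $\pi^{01}$ couple $a^0$ with $b^1$, and let $\pi^{10}$ couple $a^1$ with $b^0$. Matching mass greedily gives each of these at most $2d$ nonzero entries. The mixture
\[
\pi=(1-2\gamma)\pi^{11}+\gamma\pi^{01}+\gamma\pi^{10}
\]
has marginals $a$ and $b$.

Suppose that $x$ has mean $0$ and variance at most $1$ under $a$, and that $y$ does under $b$. Then $\E_{a^1}x^2\le2$ and $\E_{a^0}x^2\le1/\gamma$. Also $|\E_{a^1}x|=\frac{\gamma}{1-\gamma}|\E_{a^0}x|\le2\sqrt\gamma$. The same bounds hold for $y$. Use the expander bound on $\pi^{11}$ and Cauchy--Schwarz on the other two terms to get
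\[
|\E_\pi x_iy_j|\le4\gamma+\delta/2+2\gamma\sqrt{2/\gamma}\le\delta .
\]
The general case follows by shifting and scaling.
\end{proof}

Let $I$ be a set of vertices that spans no arc, not even a loop. The Schur complement $L_\Sc$ of $L$ onto the remaining vertices is again Eulerian. Its graph keeps the arcs that avoid $I$. For each $v\in I$ of out-degree $d_v$, it adds the arcs $i\to j$ with weights $w_{iv}w_{vj}/d_v$.

\begin{lemma}\label{lem:indep}
Let $L$ be an instance with $m$ arcs, let $I\not\ni v_0$ span no arc, and let $F$ be a set disjoint from $I$. In time $m\delta^{-O(1)}$ we can compute an instance $L'$ on the vertices outside $I$, with $m\delta^{-O(1)}$ arcs and $\mu'=3\mu/4$. Each vertex has the same out-degree, and the same out-weight into $F$, in $L'$ as in $L_\Sc$. An $\eps$-solver for $L'$ gives a $3(\eps+\delta)$-solver for $L$.
\end{lemma}

\begin{proof}
Split the arcs added for $v\in I$ according to whether their head lies in $F$. Each of the two parts has weights $Da_ib_j$ for some $D\ge 0$ and probability vectors $a,b$. Replace these by $D\pi_{ij}$, using Lemma~\ref{lem:coupling} with error $\delta/2$. This preserves the degrees within each part. The bilinear form $y\tp L_\Sc x$ changes by at most $\frac\delta2D\sqrt{\Var_ax\Var_by}$. The part contributes
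\[
\tfrac D2\sum_{i,j}a_ib_j(x_i-x_j)^2\ge\tfrac D2(\Var_ax+\Var_bx)
\]
to $\nm x^2_{U_\Sc}$, and similarly for $y$. Summing over the parts gives $L'-L_\Sc\lhd\delta U_\Sc$.

Let $C$ be the complement of $I$. If $(Lz)_I=0$, then
\begin{equation}\label{eq:harm}
\nm z_U^2=z\tp Lz=z_C\tp L_\Sc z_C=\nm{z_C}^2_{U_\Sc}.
\end{equation}
Every vector on $C$ extends to such a $z$. Hence $U_\Sc\succeq\mu\,\St$ on $C$, and we may take $\mu'=3\mu/4$.

To solve $Lx=b$, approximately solve $L_\Sc x_C=b_C-L_{CI}L_{II}^{-1}b_I$, and then solve the equations indexed by $I$ exactly. The matrix $L_{II}$ is diagonal. The error $z$ satisfies $(Lz)_I=0$, so~\eqref{eq:harm} applies to it. Each new arc of $L_\Sc$ shortcuts two arcs of $L$, so $\nm{x_C}_{U_\Sc}^2\le2\nm x_U^2$. By Lemma~\ref{lem:basic}(ii), the relative error is at most $2\sqrt2(\eps+\delta)$.
\end{proof}

\subsection{Making a Block Independent}

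Call a set $F\not\ni v_0$ \emph{$\gamma$-light} if each of its vertices sends at most a $\gamma$ fraction of its out-degree into $F$. Loops are counted.

\begin{lemma}\label{lem:square}
If $F$ is $\gamma$-light in an instance $L$ with $m$ arcs, then in time $m\delta^{-O(1)}$ we can compute an instance $L'$ on the same vertices in which $F$ is $\gamma^2$-light. It has $m\delta^{-O(1)}$ arcs, at most twice the total weight, and $\mu'=3\mu/4$. An $\eps$-solver for $L'$ gives a $3(\eps+\delta)$-solver for $L$.
\end{lemma}

\begin{proof}
Create a copy $u'$ of each $u\in F$, and put $u'=u$ for $u\notin F$. Replace each arc $u\to v$ by the two arcs $u\to v'$ and $u'\to v$, both of the same weight. Call the result $\hat L$.

If $Lx=b$, then $\hat L\hat x=\hat b$, where $\hat x_u=\hat x_{u'}=x_u$, $\hat b_u=\hat b_{u'}=b_u$ on $F$, and $\hat b_u=2b_u$ elsewhere. We have $\nm{\hat x}^2_{\hat U}=2\nm x_U^2$. For any $z$, the average $\bar z_u=(z_u+z_{u'})/2$ satisfies $2\nm{\bar z}_U^2\le\nm z^2_{\hat U}$ by convexity. So averaging turns an $\eps$-solver for $\hat L$ into an $\eps$-solver for $L$.

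If $z_{v_0}=0$, let $y_u=(z_u^2+z_{u'}^2)^{1/2}$. The triangle inequality in the plane gives $\nm z^2_{\hat U}\ge\nm y_U^2\ge\mu\nm z_2^2$. Thus $\hat L$ is an instance with the same $\mu$.

The new copies span no arc, so we can eliminate them by Lemma~\ref{lem:indep}. A vertex of $F$ sends at most a $\gamma$ fraction of its weight to the copies, and none to $F$. Each copy sends at most a $\gamma$ fraction to $F$. Hence $F$ becomes $\gamma^2$-light.
\end{proof}

\begin{lemma}\label{lem:reroute}
If $F$ is $\gamma$-light with $\gamma=\delta^2/32$, then in linear time we can compute an Eulerian $L'$ in which $F$ spans no arc and $L'-L\lhd\delta U$. It has $O(m)$ arcs and at most twice the total weight.
\end{lemma}

\begin{proof}
For $u\in F$, give each arc $u\to c$ with $c\notin F$ a capacity of $2\gamma w_{uc}$. These capacities sum to at least the weight that $u$ sends into $F$. Distribute that weight over them greedily, and move each piece of an arc $u\to v$ to the corresponding path $u\to c\to v$. Summing over the pieces,
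\[
\sum w(x_c-x_u)^2\le4\gamma\nm x_U^2,\qquad
\sum w(y_c-y_v)^2\le8\gamma\nm y_U^2+4\nm y_U^2\le8\nm y_U^2 .
\]
Now apply~\eqref{eq:detour} and Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:elim}]
Let $\delta=2^{-t^2}$. We run $t$ rounds, each as follows.

Delete the loops, and select each vertex other than $v_0$ with probability $\frac14$. Keep a selected vertex if at most half of its out-weight goes to selected vertices. By Markov's inequality, at least $(\nu-1)/8$ vertices are kept on average, where $\nu$ is the current number of vertices. So $O(1)$ expected trials give a $\frac12$-light set $F$ of size exactly $\lceil\nu/16\rceil$. Apply Lemma~\ref{lem:square} a total of $\lceil\log\log(32/\delta^2)\rceil=O(\log t)$ times, then apply Lemma~\ref{lem:reroute}, and finally eliminate $F$ by Lemma~\ref{lem:indep}.

There are $s=O(t\log t)$ steps in all. Each multiplies the number of arcs by at most $2^{O(t^2)}$, the total weight by at most $2$, and $\mu$ by $3/4$. This gives (i), (ii) and the time bound, because $t^3\log t=o(t^4)$. Each step turns an error $\eps$ into at most $3(\eps+\delta)$. A $\delta$-solver for the last instance therefore gives error at most $3^{s+1}\delta\le\frac12$ for $L$.
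\end{proof}

\section{Thinning the Skew-Symmetric Part}\label{sec:skew}

\begin{theorem}\label{thm:skew}
Let $L=U+S_f$ be a padded admissible instance. In expected time $\Ot(m)$ we can compute a random circulation $\tilde f$ and a random Laplacian $N$ such that, for some $\beta=O(\log^2\la)$:
\begin{enumerate}[(i)]
\item $S_{\tilde f}-S_f\lhd N$, and $N-A_{\tilde f}$ is a Laplacian;
\item $\E N\preceq\beta U$;
\item $\tilde f$ has $O(m/\la^4+\la^2\nu)$ arcs, $N$ has $O(\la m)$ edges, and $\tr N=O(\beta\tr U)$.
\end{enumerate}
\end{theorem}

Only (ii) is a statement about expectations. The other two hold for every outcome.

\subsection{Random Shortcuts}

\begin{lemma}\label{lem:halve}
Let $D$ be a flow with $k$ arcs of value $1$ on $n'$ vertices, and let $h\ge1$ be an integer. In expected time $O(k+h^2n')$ we can compute a flow $\tilde D$ and a Laplacian $N$ with
\[
S_{\tilde D}-S_D\lhd N,\qquad \E\big[N+A_{\tilde D}\big]\preceq O(h^2)\,A_D .
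\]
In expectation, $\tilde D$ has $O(k/2^h+h^3n')$ arcs and $N$ has $O(k)$ edges.
\end{lemma}

\begin{proof}
We first describe one halving step. Let $G_0$ be the undirected multigraph of $D$. For $r=1,\dots,h$, build $G_r$ as follows.
\begin{enumerate}
\item Assign each edge of $G_{r-1}$ to one of its endpoints.
\item At each vertex, split the assigned edges into blocks of size $2h$. \emph{Retire} the edges left over, of which there are fewer than $2h$.
\item In each block choose a uniformly random perfect matching. For each matched pair $\{a,v\},\{v,b\}$ at a vertex $v$, put the edge $\{a,b\}$ in $G_r$.
\end{enumerate}
Loops are kept, and their two ends are treated as distinct. Finally retire all edges of $G_h$. Since $G_r$ has at most $k/2^r$ edges, at most $k/2^h+2h^2n'$ edges are retired in total.

Consider a block at $v$ with far endpoints $a_1,\dots,a_{2h}$, and put $y_i=x_{a_i}-x_v$. Two given edges of the block are matched with probability $1/(2h-1)$. So the expected energy of the new edges is
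\[
\frac1{2h-1}\sum_{i<j}(y_i-y_j)^2\le\frac{2h}{2h-1}\sum_iy_i^2 .
\]
It follows that, for all $r\le h$,
\begin{equation}\label{eq:diffuse}
\E G_r\preceq\Big(1+\frac1{2h-1}\Big)^hG_0\preceq3A_D .
\end{equation}

Orient each retired edge uniformly at random, and pass the orientations down: if $\{a,b\}$ is oriented $a\to b$, orient the two edges that formed it as $a\to v\to b$. Let $\Gamma^*$ and $\Gamma$ be the resulting unit flows on the retired edges and on $G_0$. By Fact~\ref{fact:matrix}, each matched pair satisfies $\arc{a,v}+\arc{v,b}-\arc{a,b}\lhd[a,v]+[v,b]$. Summing over all pairs gives $S_\Gamma-S_{\Gamma^*}\lhd\sum_{r<h}G_r$.

Let $D'$ consist of the arcs of $D$ whose direction agrees with $\Gamma$. Then $S_D+S_\Gamma=2S_{D'}$, and so
\[
\big(2S_{D'}-S_{\Gamma^*}\big)-S_D\lhd\sum_{r<h}G_r .
\]
We also have $A_{\Gamma^*}\preceq\sum_{r\le h}G_r$. Each arc of $D$ lies in $D'$ with probability $\frac12$, so $\E[2A_{D'}]=A_D$.

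Now start from $D_0=D$ and repeat the step $h$ times, with $D_{i+1}=D_i'$. Use the index $i$ for the objects of the step applied to $D_i$, and output
\[
\tilde D=2^hD_h-\sum_{i<h}2^i\Gamma_i^*,\qquad N=\sum_{i<h}2^i\sum_{r<h}G_{i,r}.
\]
The errors add up to $S_{\tilde D}-S_D\lhd N$. Since $\E[2^iA_{D_i}]=A_D$, the bound on the expectation follows from~\eqref{eq:diffuse}. The size and time bounds follow from $\E|D_i|=k/2^i$.
\end{proof}

\subsection{Random Stars}

The next lemma loses a polylogarithmic factor, but it runs in linear time on dense graphs.

\begin{lemma}\label{lem:stars}
Let $G$ be a loopless unweighted multigraph with $m'\le n^{O(1)}$ edges and at most $\min\{n,n'\}$ vertices, where $n^{1/3}\le n'\le n^{O(1)}$. In expected time $O(m')+n'\log^{O(1)}n$ we can split its edges into $O(n'\log n)$ leftover edges and $O(\log n)$ groups $G_r$, and give each vertex $u$ of $G_r$ a center $c_r(u)$. The two endpoints of an edge of $G_r$ have the same center, and
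\[
Q=\sum_r\sum_u\deg_{G_r}(u)\,[u,c_r(u)]\qquad\text{satisfies}\qquad\E Q\preceq\log^{O(1)}n\cdot G .
\]
\end{lemma}

\begin{proof}
Let $s=\lceil16n'\log n\rceil$. While $k>s$ edges remain, run the following trial. Draw $s$ of them independently and uniformly, and apply Theorem~\ref{thm:sw} to the sample $\hat G$. Let $d(u)$ be the degree of $u$ among the remaining edges, and let $\hat d(u)$ be its degree within its own part of $\hat G$. Call $u$ \emph{bad} if $d(u)>16(k/s)\hat d(u)$. Refine the partition by making each bad vertex a singleton.

The values $\hat d(u)$ of the bad vertices sum to at most $s/8$. So the refined partition cuts at most $s/4$ sampled edges. By Hoeffding's inequality, a fixed partition that cuts more than $k/2$ remaining edges has this property with probability at most $e^{-s/8}$. There are at most $n^{n'}$ partitions. Hence, with probability at least $\frac12$, at least half of the remaining edges lie inside refined parts. In that case we accept the trial, and these edges form the next group. Otherwise we repeat it. The number of remaining edges decreases geometrically, which gives the time bound.

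After accepting, choose a center $c$ in each part $X$ of the unrefined partition, with probability proportional to $\hat d(c)$. The expectation of $\sum_{u\in X}\hat d(u)(x_u-x_c)^2$ is twice the minimum in Theorem~\ref{thm:sw}. The new group touches no bad vertex. Given the sample, its expected contribution to $Q$ is therefore at most $32\kappa(k/s)\hat G$. Finally, $\E[(k/s)\hat G]\preceq G$, and conditioning on acceptance at most doubles this bound.
\end{proof}

\subsection{General Weights}

\begin{proof}[Proof of Theorem~\ref{thm:skew}]
Let $\Lambda$ be a power of two of order $\log^Cn$, where the constant $C$ is large compared with the exponents in Lemma~\ref{lem:stars}. Let $\hat w_e$ be the weight $w_e$ rounded down to a power of two.

\medskip\noindent\emph{Step 1: splitting the values.}
We have $0\le f_e<2\hat w_e$. Split the arc of $e$ into parallel \emph{pieces} of two kinds. There are $O(\log\Lambda)=O(\la)$ \emph{digits}, whose values are distinct powers of two in $[\hat w_e/\Lambda^3,\hat w_e]$. There is also one \emph{remainder}, of value at most $\hat w_e/\Lambda^3$.

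A digit of value $2^j$ has \emph{class} $j$ and \emph{threshold} $2^j\Lambda^2$. A remainder has class $\log\hat w_e$ and threshold $\hat w_e$. There are $O(\log n)$ classes of each kind.

\medskip\noindent\emph{Step 2: moving the pieces along a tree.}
Let $T$ be a maximum spanning tree for the weights $\hat w$, rooted at $v_0$. With these weights, $T\preceq U$. Process its vertices from the leaves up. The \emph{volume} of a vertex is its unweighted degree in $U$ plus the volumes of its unmarked children. Mark the vertex if its volume exceeds $\Lambda$. Call the edge from a marked vertex to its parent \emph{cut}. At most $2m/\Lambda$ edges are cut.

For a threshold $\tau$, let $T_\tau$ be the forest of uncut tree edges $\ell$ with $\hat w_\ell\ge\tau$. Move each piece $(u,v)$ of threshold $\tau$ to $(u',v')$, where $u'$ and $v'$ are the top vertices of the components of $u$ and $v$ in $T_\tau$. Delete the pieces that become loops. This takes time $\Ot(m)$: find $T$ by~\cite{Yao75}, and process the thresholds in decreasing order with a union--find structure.

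By the volume bound, each endpoint travels along at most $\Lambda$ tree edges. For the same reason, a tree edge $\ell$ is used by pieces from at most $\Lambda$ edge endpoints. By the choice of thresholds, the pieces from one endpoint that use $\ell$ have total value at most $3\hat w_\ell/\Lambda^2$. So the total value passing through $\ell$ is at most $3\hat w_\ell/\Lambda$.

Apply Fact~\ref{fact:matrix}(iii) to the walk $u',\dots,u,v,\dots,v'$. It has one side $p=e_v-e_u$ and $k\le2\Lambda$ tree sides $q_i$. Bound $p\wedge q_i\lhd k^{-1}pp\tp+kq_iq_i\tp$, and $q_i\wedge q_j\lhd q_iq_i\tp+q_jq_j\tp$. This gives
\[
\arc{u,v}-\arc{u',v'}+(\text{the tree arcs of the walk})\ \lhd\ [u,v]+4\Lambda\sum_iq_iq_i\tp .
\]
Let $f^1$ consist of the moved pieces together with the negated tree arcs, each carrying the value of its piece. The tree arcs merge into at most $\nu-1$ arcs, whose values can be found by subtree sums. Summing over all pieces,
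\[
S_{f^1}-S_f\lhd U+12T\preceq13U .
\]
The tree arcs contribute at most $U$ to $A_{f^1}$. We also have $[u',v']\preceq2[u,v]+4\Lambda\sum_iq_iq_i\tp$. Summing this over the digits and over the remainders gives
\begin{equation}\label{eq:moved}
A_{\text{moved digits}}\preceq14U,\qquad
\sum_{\text{moved remainders}}\frac{\hat w_e}{\Lambda^3}\,[u',v']\preceq\frac6\Lambda U .
\end{equation}

\medskip\noindent\emph{Step 3: counting endpoints.}
Suppose that a piece of $e=\{u,v\}$ with threshold $\tau$ survives. Then the tree path from $u$ to $v$ leaves the component of $u$ in $T_\tau$ through some edge $\ell$. Since $T$ is a maximum spanning tree, $\hat w_\ell\ge\hat w_e$. So either $\ell$ is cut, or $\hat w_e\le\hat w_\ell<\tau$. The same holds at $v$, and each tree edge touches at most two components.

For a remainder, the second case is impossible. Hence each class of remainders touches at most $4m/\Lambda$ vertices. For a digit of class $j$, the second case forces $2^j\le\hat w_\ell<2^j\Lambda^2$, which holds for only $2\log\Lambda$ values of $j$ for each $\ell$. If the digits of class $j$ touch $n_j$ vertices, it follows that
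\[
\sum_jn_j=O\big(\nu\log\Lambda+(m/\Lambda)\log n\big).
\]

\medskip\noindent\emph{Step 4: thinning.}
Apply Lemma~\ref{lem:halve} with $h=\lceil5\log\la\rceil$ to each class of digits, scaled by its value. There are $O(\la m)$ digits. So the expected number of resulting arcs is
\[
O\Big(\la m/2^h+h^3\sum_jn_j\Big)=O(m/\la^4+\la^2\nu).
\]
By~\eqref{eq:moved}, the error bounds and the Laplacians of the new arcs have total expectation at most $O(h^2)U$.

Apply Lemma~\ref{lem:stars} to each class $j$ of remainders, with $n'=\lceil4m/\Lambda\rceil$, and call its star Laplacian $Q_j$. Keep the leftover arcs. Replace each grouped arc $(u,v)$ with center $c$ by the arcs $(u,c)$ and $(c,v)$ of the same value, and merge parallel arcs. By Fact~\ref{fact:matrix}, $(2^j/\Lambda^3)Q_j$ bounds both the error and the Laplacian of the new arcs. By~\eqref{eq:moved} and the choice of $\Lambda$, the sum of these matrices over $j$ has expectation at most $U$. All classes together take expected time $O(m)$ and leave $O(m\log^2n/\Lambda)$ arcs.

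\medskip\noindent\emph{Step 5: the output.}
Let $\tilde f$ consist of the tree arcs and the arcs produced in Step 4. Let $N$ be the sum of $13U$, the error bounds of Step 4, and $A_{\tilde f}$. Then (i) holds. It implies $S_{\tilde f}\one=S_f\one=0$, so $\tilde f$ is a circulation. We have shown that $\E N\preceq O(h^2)U$, and that the three bounds in (iii) hold in expectation.

Repeat the construction until all three quantities are at most six times their bounds. By Markov's inequality, each attempt succeeds with probability at least $\frac12$. So this at most doubles $\E N$.
\end{proof}

\section{Preconditioning with Errors Bounded in Expectation}

\begin{theorem}\label{thm:sparsify}
Let $L$ be an admissible instance. There is a solver for $L$ that takes expected time $\Ot(m)$ and makes $O(\log^2\la\cdot\log\log\la)$ calls to solvers for other instances on the same vertices. Each of these has $O(m/\la^3+\la^{28}\nu)$ edges, and spread at most $\la^{O(1)}$ times that of $L$.
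\end{theorem}

\subsection{Absorbing the Error into the Preconditioner}

The first lemma is the partial symmetrization of~\cite{KMP22}, stated for randomized solvers.

\begin{lemma}\label{lem:partial}
Let $\theta\ge2$ and $L_\theta=L+(\theta-1)U$. With $O(\theta\log\theta)$ calls to a solver for $L_\theta$, and $O(m)$ time per call, we get a solver for $L$.
\end{lemma}

\begin{proof}
If $Lx=b$, then $L_\theta\dg b=x-(\theta-1)L_\theta\dg Ux$. The symmetric part of $L_\theta$ is $\theta U$, so Fact~\ref{fact:matrix}(iv) gives $\nm{L_\theta\dg Ux}_U\le\nm x_U/\theta$. Hence $\nm{L_\theta\dg b-x}_U\le(1-1/\theta)\nm x_U$, and in particular $\nm{L_\theta\dg b}_U\le2\nm x_U$. A $\frac1{4\theta}$-solver for $L_\theta$ is therefore a $(1-\frac1{2\theta})$-solver for $L$. Apply Lemma~\ref{lem:basic}(i) twice.
\end{proof}

\begin{lemma}\label{lem:dom}
Let $E$ be a random matrix and $N$ a random Laplacian, with $E\lhd N$ always and $\E N\preceq U/400$. Suppose that $M=L+E+2N$ is always an Eulerian Laplacian. Then drawing $M$ and calling a $\frac14$-solver for it is a solver for $L$.
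\end{lemma}

\begin{proof}
We have $U+N\preceq U_M\preceq U+3N$. Let $x=L\dg b$ and $z=M\dg b-x$. Then $Mz=-(E+2N)x$, so
\[
\nm z_{U_M}^2=z\tp Mz\le3\nm z_N\nm x_N\le3\nm z_{U_M}\nm x_N .
\]
Thus $\nm z_{U_M}\le3\nm x_N$, and $\nm{M\dg b}_{U_M}\le\nm x_U+5\nm x_N$. The vector $x$ is fixed, so the root mean square of $\nm x_N$ is at most $\nm x_U/20$. Since $U\preceq U_M$, the relative error is at most $\frac3{20}+\frac14\cdot\frac54<\frac12$.
\end{proof}

\subsection{Sampling the Symmetric Part}

\begin{lemma}\label{lem:sym}
Let $M=U+S_f$ be a padded admissible instance, where $f$ has $k$ arcs and $U-A_f$ is a Laplacian. There is a solver for $M$ that takes expected time $\Ot(m+k)$ and makes $O(1)$ calls to a solver for a random instance $\tilde M$. This instance has $O(k+\la^{28}\nu+m/\la^4)$ edges, and spread $O(\la^9)$ times that of $M$.
\end{lemma}

\begin{proof}
\emph{Construction.}
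Let $Y_1$ be the set of edges of $U$ that neither carry an arc of $f$ nor belong to $\St$. Put $q=\lceil\la^{28}\rceil$. For $i=1,\dots,q$, form the connected graph consisting of $Y_i$ and the edges of $\St$, the latter with their weights in $U$ divided by $q$. Apply Theorem~\ref{thm:js}(ii) to it with $c=32$, obtaining $H_i$ and $\tau^{(i)}$. Let $Y_{i+1}$ be $Y_i$ without the edges of $H_i$.

Let $Y=Y_{q+1}$, and let $H$ be the subgraph of $U$ on the edges outside $Y$. It has $O(k+q\nu+m/\la^4)$ edges, and $\sum_iH_i\preceq H$. By convexity of the matrix inverse, $H\dg\preceq q^{-2}\sum_iH_i\dg$. So the numbers $\tau_e=q^{-2}\sum_i\tau^{(i)}_e$ for $e\in Y$ satisfy
\[
\tau_e\ge w_e\mathrm R_H(e),\qquad\sum_{e\in Y}\tau_e\le m\la^{18}/q\le m/\la^{10}.
\]
Keep each $e\in Y$ independently with probability $p_e=\min\{1,\la\tau_e+\la^{-9}\}$, giving it weight $w_e/p_e$. Repeat until at most $4m/\la^9$ edges are kept. Each attempt succeeds with probability at least $\frac12$.

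Let $\tilde U$ be $H$ plus the kept edges, and let $\tilde M=\tilde U+S_f$. The subgraph $H$ contains $\St$ and the support of $f$ at full weight. So $\tilde M$ is an instance with $\tilde\mu=\mu/200$, and it has the stated size and spread.

\medskip\noindent\emph{The error of the sample.}
Fix $b$, and let $x=M\dg b$. Put $r=(U-\tilde U)x$ and $\sigma=\nm r_{H\dg}$. By independence, with a factor $2$ for the conditioning,
\[
\E\sigma^2\le2\sum_{e=\{u,v\}\in Y}\frac{1-p_e}{p_e}\,w_e^2(x_u-x_v)^2\,\mathrm R_H(e)\le\frac2\la\nm x_U^2 .
\]
We have $\tilde M\dg b-x=\tilde M\dg r$, and both $U$ and $\tilde U$ dominate $H$. Fact~\ref{fact:matrix}(iv) and the identity $\nm x^2_{\tilde U}=\nm x_U^2-x\tp r$ give
\[
\nm{\tilde M\dg b-x}_{\tilde U}\le\sigma,\qquad\nm x_{\tilde U}\le\nm x_U+\sigma .
\]
Let $y$ be the output of an $\eps_0$-solver for $\tilde M$ on $b$, where $\eps_0$ is a small constant. In root mean square,
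\begin{equation}\label{eq:y}
\nm{y-x}_{\tilde U}=O(\eps_0+\la^{-1/2})\nm x_U,\qquad\nm y_{\tilde U}=O(1)\nm x_U .
\end{equation}

\medskip\noindent\emph{Returning to the norm of $U$.}
The matrix $\tilde U$ need not dominate a constant multiple of $U$, so~\eqref{eq:y} is not yet enough. Define
\[
W=2(U+\tilde U)\dg\,\tilde U .
\]
For any $z$, the vector $a=Wz$ satisfies
\[
\nm a_U^2+\nm a_{\tilde U}^2=2a\tp\tilde Uz\le\nm a_{\tilde U}^2+\nm z^2_{\tilde U}.
\]
Hence $\nm{Wz}_U\le\nm z_{\tilde U}$. The equality above also gives $\nm{Wz}_{U+\tilde U}\le2\nm z_{\tilde U}$. Moreover $Wx-x=-(U+\tilde U)\dg r$, so $\nm{Wx-x}_U\le\sigma$.

Our solver returns the vector $y'$ obtained by applying an $\eps_0$-solver for $U+\tilde U$, from Theorem~\ref{thm:js}(i), to $2\tilde Uy$. Then
\[
\nm{y'-x}_U\le\nm{y'-Wy}_{U+\tilde U}+\nm{y-x}_{\tilde U}+\sigma .
\]
By~\eqref{eq:y}, the root mean square of the right side is $O(\eps_0+\la^{-1/2})\nm x_U$. This is at most $\frac12\nm x_U$ when $\eps_0$ is small enough.
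\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparsify}]
Pad $L$, and write the result as $U+S_f$. Take $\theta=400\beta$, with $\beta\ge1$ as in Theorem~\ref{thm:skew}. By Lemma~\ref{lem:partial}, it suffices to make $O(\theta\log\theta)$ calls to a solver for $L_\theta=\theta U+S_f$.

For each call, draw fresh $\tilde f$ and $N$ from Theorem~\ref{thm:skew}. Apply Lemma~\ref{lem:dom} to $L_\theta$ with $E=S_{\tilde f}-S_f$. This reduces the call to $O(1)$ solves in
\[
M=\theta U+2N+S_{\tilde f}.
\]
By Theorem~\ref{thm:skew}, $M$ is an Eulerian Laplacian with $O(\la m)$ edges. Its symmetric part dominates $U$ and has trace $O(\theta\tr U)$. Pad $M$ and apply Lemma~\ref{lem:sym} with $k=O(m/\la^4+\la^2\nu)$.
\end{proof}

\section{The Solver}\label{sec:solver}

\subsection{The Recursion}

Set
\[
t=\lfloor(\log\la)^{1/4}\rfloor,\qquad K=(16/15)^t,\qquad d=\lceil C\la\rceil
\]
for a large constant $C$. Note that $K\le2^{t^4}\le\la$. The solver is $\textsc{Solve}(L,b,0)$, defined as follows.

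\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
$\textsc{Solve}(L,b,j)$
\begin{enumerate}
\item If $j=d$, pad $L$ and use Theorem~\ref{thm:base}.
\item Otherwise compute $L'$ by Theorem~\ref{thm:elim}.
\item Build a solver for $L'$ by Theorem~\ref{thm:sparsify}, answering its calls by $\textsc{Solve}(\cdot,\cdot,j+1)$.
\item Refine it to a $2^{-t^2}$-solver by Lemma~\ref{lem:basic}(i), and use this to answer the query $b$ as in Theorem~\ref{thm:elim}(iii).
\end{enumerate}
\end{minipage}}
\end{center}

\begin{lemma}\label{lem:sparsecase}
$\textsc{Solve}(L,\cdot,0)$ is a solver for the input, with expected running time $\Ot(m)$.
\end{lemma}

\begin{proof}
Each level multiplies the spread by at most $\la^{O(1)}$, and divides the number of vertices by at most $2^t$. Over $d$ levels both factors are $n^{o(1)}$. So every instance to which we apply a black box is admissible, with one common exponent in the bound on the spread. Correctness now follows by induction from depth $d$ upward.

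An instance at depth $j$ has at most $nK^{-j}$ vertices. We claim that it has at most $m_j=\la^{29}mK^{-j}$ edges. Indeed, elimination produces $O(\la m_j)$ edges. The instances at depth $j+1$ then have
\[
O\big(m_j/\la^2+\la^{28}nK^{-j-1}\big)\le m_{j+1}
\]
edges, because $K\le\la$ and $n\le m$.

One invocation makes $O(t^2\log^2\la\cdot\log\log\la)$ recursive calls. Since $\log\la<(t+1)^4$, this is polynomial in $t$, and hence at most $K/2$ for large $n$. The total expected time is therefore
\[
\sum_{j<d}(K/2)^j\,\Ot(m_j)+(K/2)^d\,m_d\log^{O(1)}n
=\Ot(m)+2^{-d}\,m\log^{O(1)}n=\Ot(m).\qedhere
\]
\end{proof}

\subsection{Linear Time on Slightly Dense Graphs}

\begin{lemma}\label{lem:densecase}
There is a solver for the input with expected running time $O(m+n\log^{O(1)}n)$.
\end{lemma}

\begin{proof}
Delete loops, and sort the arcs into $O(\log n)$ classes $2^j\le w_a<2^{j+1}$. Apply Lemma~\ref{lem:stars} to each class with $n'=n$, and let $Q=\sum_j2^{j+1}Q_j$. Choose $\delta=\log^{-O(1)}n$ small enough that $N=\delta Q$ satisfies $\E N\preceq U/400$.

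Consider one group, and let $d_u$ be the total weight of its arcs entering or leaving $u$. Put $\rho=\delta^2/(C\log n)$ for a large constant $C$. Keep each arc $a=(u,v)$ of the group independently with probability $p_a=\min\{1,w_a(1/d_u+1/d_v)/\rho\}$. Give it weight $\tilde w_a=w_a/p_a$ if it is kept, and $\tilde w_a=0$ otherwise. With high probability $O(n/\rho)$ arcs are kept.

The matrices $(\tilde w_a-w_a)e_ve_u\tp/\sqrt{d_ud_v}$ are independent, with mean zero and norm at most $\rho$. Both of their variance sums are diagonal, with entries at most $\rho$. By Fact~\ref{fact:bern}, with high probability their sum has norm at most $\delta$. The scalar case of the same fact shows that the in-weight and the out-weight of each $u$ change by at most $\delta d_u$. As with the black boxes, we treat these events as certain.

Move the signed weight $w_a-\tilde w_a$ from each grouped arc $u\to v$ to the path $u\to c\to v$ through its center. By~\eqref{eq:detour}, the group changes $y\tp Lx$ by
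\[
\sum_a(w_a-\tilde w_a)(y_v-y_c)(x_u-x_c).
\]
The norm bound therefore shows that the total change $E$ satisfies $E\lhd\delta Q=N$.

After merging, the arcs that a group adds between $u$ and its center have weight at least $-\delta d_u$. Adding $2N$ makes them nonnegative. So $M=L+E+2N$ is an Eulerian Laplacian with $n\log^{O(1)}n$ arcs. It has $U_M\succeq U$ and polynomial trace, so it is admissible. Pad it, solve it by Theorem~\ref{thm:base}, and apply Lemma~\ref{lem:dom}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Merge parallel arcs, so that $m\le n^2$. If $\log(1/\eps)\ge n^3$, use Gaussian elimination. Otherwise take the faster of the solvers in Lemmas~\ref{lem:sparsecase} and~\ref{lem:densecase}. Refine it to an $\eps\sqrt{p/2}$-solver, using $O(\log(1/\eps p))$ calls. By Markov's inequality, the idealized algorithm exceeds error $\eps$ with probability at most $p/2$. Its expected time is as claimed, and in particular at most $n^6$.

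Stop the actual algorithm after $4n^6/p$ steps. The idealized algorithm reaches this limit with probability at most $p/4$. The limit is polynomial in $n$, so we can make the total probability that some high-probability event fails at most $p/(4n^6)$. Such failures add $O(1)$ to the expected time, and the overall failure probability is at most $p$.
\end{proof}

\appendix

\section{Matrix Facts and Omitted Proofs}\label{app:facts}

\begin{fact}\label{fact:matrix}
\begin{enumerate}[(i)]
\item If $E_1\lhd N_1$ and $E_2\lhd N_2$, then $E_1\pm E_2\lhd N_1+N_2$.
\item For all vectors $p,q$ and all $s>0$, we have $p\wedge q\lhd s\,pp\tp+s^{-1}qq\tp$.
\item For vertices $u_0,\dots,u_k$ and $p_i=e_{u_i}-e_{u_{i-1}}$,
\[
\sum_{i=1}^k\arc{u_{i-1},u_i}-\arc{u_0,u_k}=\sum_{i<j}p_i\wedge p_j .
\]
\item If $L$ is strongly connected and Eulerian, and $r\perp\one$, then $\nm{L\dg r}_U\le\nm r_{U\dg}$.
\end{enumerate}
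\end{fact}

\begin{proof}
Part (i) is Cauchy--Schwarz. For (ii), $y\tp(p\wedge q)x$ is the determinant of the two vectors $(s^{1/2}p\tp y,\,s^{-1/2}q\tp y)$ and $(s^{1/2}p\tp x,\,s^{-1/2}q\tp x)$. Its absolute value is at most the product of their lengths. Part (iii) follows by induction from
\[
\arc{u_0,u_{k-1}}+\arc{u_{k-1},u_k}-\arc{u_0,u_k}=(p_1+\dots+p_{k-1})\wedge p_k .
\]
For (iv), the vector $z=L\dg r$ satisfies $\nm z_U^2=z\tp Lz=z\tp r\le\nm z_U\nm r_{U\dg}$.
\end{proof}

\begin{fact}[Matrix Bernstein inequality~\cite{Tro12}]\label{fact:bern}
Let $X_a$ be independent $\nu\times\nu$ random matrices of mean zero. Suppose that each $\nm{X_a}_2$, as well as $\nm{\sum_a\E X_aX_a\tp}_2$ and $\nm{\sum_a\E X_a\tp X_a}_2$, is at most $\rho$. Then for $0<\delta\le1$,
\[
\Pr\Big[\Big\|\sum_aX_a\Big\|_2\ge\delta\Big]\le2\nu\,e^{-\delta^2/(3\rho)} .
\]
\end{fact}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
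For (i), start from $x_0=0$, and obtain $x_{i+1}$ by adding to $x_i$ the output of the solver on $b-Lx_i$. Given $x_i$, the expected squared error of $x_{i+1}$ is at most $\eps^2\nm{x_i-L\dg b}_U^2$.

For (ii), the hypothesis gives $(1-\delta)U\preceq U_{L'}\preceq(1+\delta)U$. Let $x=L\dg b$ and $z=(L')\dg b-x$. Then
\[
(1-\delta)\nm z_U^2\le z\tp L'z=z\tp(L-L')x\le\delta\nm z_U\nm x_U .
\]
So $\nm z_U\le\frac\delta{1-\delta}\nm x_U$ and $\nm{(L')\dg b}_U\le\frac1{1-\delta}\nm x_U$. The total relative error is at most
\[
\frac\delta{1-\delta}+\frac\eps{1-\delta}\sqrt{\frac{1+\delta}{1-\delta}}\le2(\eps+\delta).\qedhere
\]
\end{proof}

\end{document}
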